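\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Proposition}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\p{\partial}
\def\ee{\mathbf e}
\def\mm{\mathbf m}
\def\nn{\mathbf n}
\def\pp{\mathbf p}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}

\title[Strictly convex rotation sets]{Strictly convex rotation sets for smooth diffeomorphisms of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$ diffeomorphisms of the two-torus, isotopic to the identity, whose rotation set is a strictly convex body, and so has uncountably many extreme points. These rotation sets are dense among the compact convex subsets of the plane. The method is to attach to each side of a polygonal rotation set a {\it network} embedded in the suspension flow, and to read the side off the cycles of the underlying {\it abstract graph}. A $C^\infty$-small perturbation creates one more cycle and breaks the side into two, each carrying a network of the same kind.
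\end{abstract}

\maketitle

\section{Introduction}

Since the work of Misiurewicz and Ziemian \cite{MZ}, the rotation set has been a central invariant for maps of the two-torus isotopic to the identity. It is compact and convex, and a basic problem is to decide which shapes occur. The vertices of a rational polygon can be produced by finitely many periodic orbits. Curved boundaries are much harder to obtain. Each extreme point needs an ergodic measure of its own, and the map must accommodate all of these measures without creating any faster orbit.

In this article we treat the problem in the smooth category. We prove that the rotation set of a $C^\infty$ diffeomorphism can be {\it strictly convex} with nonempty interior, and that such rotation sets approximate every compact convex set. In particular, the question of whether a rotation set can have uncountably many extreme points has a positive answer in class $C^\infty$.

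Our approach resembles the way Siconolfi and Sorrentino \cite{SS} solve Eikonal equations on networks. They reduce the local problem on each arc to a single datum, obtained by a quadrature, and settle the global problem on an abstract graph. There the critical value is bounded on one side by subsolutions and on the other by cycles of zero weight.

A side of a rotation polygon admits the same description. We attach to it a network in the three-dimensional suspension, made of two loops, which carry the endpoints of the side, and of a third cycle joining them. At first this cycle cannot be traveled, because it is blocked by two tubes of closed orbits. An arbitrarily small perturbation opens both tubes. The cycle then produces a new vertex near the middle of the side, and a quadrature along its arcs gives subsolutions for the two new sides. The main work is to reproduce the whole structure on each new side while keeping the perturbation small in every $C^k$ norm.

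We do not obtain area-preserving or real-analytic examples, and we do not prescribe the limit shape exactly.

\subsection{Previous related literature}
Kwapisz realized every rational polygon by a $C^\infty$ diffeomorphism \cite{K92}, and a set with infinitely many vertices by a $C^1$ diffeomorphism \cite{K95}. Boyland, de Carvalho and Hall \cite{BCH} described a family of homeomorphisms in which rational vertices accumulate on one or two irrational extreme points. All these sets have countably many extreme points. Passeggi \cite{P} showed that rational polygons are $C^0$-generic, and Le Calvez and Tal \cite{LT} found convex sets that are not rotation sets. The existence of a rotation set with uncountably many extreme points is recorded as open in \cite{GT} and \cite{FT}; see \cite{PBC} for the related question of roundness.

Several ideas below come from elsewhere. From \cite{SS} we take the language of networks and subsolutions, although no theorem of that paper is needed. Lemma \ref{soft} is a version, suited to our purposes, of the theorem of Berger, Gourmelon and Helfter \cite{BGH} on renormalizations of maps close to the identity, which builds on work of Turaev \cite{T}. We include a proof, which follows their idea of using vector fields conjugate to their own multiples. Integer changes of coordinates in the suspension were used in rotation theory by Kwapisz \cite{K02}. The final limit is in the spirit of Anosov and Katok \cite{AK}.

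\section{Preliminaries on Rotation Theory}

Smooth means $C^\infty$. We set $\T=\R/\Z$ and write $|x|$ for the distance of $x\in\T$ from $0$. For $i\in\{1,2\}$ we set $i'=3-i$. By $\cone(\cdot)$ we mean the set of nonnegative linear combinations.

\subsection{Rotation sets}
Let $F:\R^2\to\R^2$ be a lift of a homeomorphism of $\T^2$ isotopic to the identity. Its {\it rotation set} $\rho(F)$ is the set of all limits of sequences $(F^{n_j}(z_j)-z_j)/n_j$ with $z_j\in\R^2$ and $n_j\to\infty$. We use the following facts.

\begin{Thm}[\cite{MZ}]\label{MZ}
The set $\rho(F)$ is nonempty, compact and convex. If $V$ is a neighborhood of $\rho(F)$, then $\rho(F')\subset V$ for every lift $F'$ uniformly close enough to $F$.
\end{Thm}

Let $X$ be a smooth vector field on $\T^3$ whose third component is positive. Following its lifted orbits from $\R^2\times\{0\}$ to $\R^2\times\{1\}$, we get a lift $F_X$ of a smooth diffeomorphism of $\T^2$ isotopic to the identity. It depends continuously on $X$ in the $C^\infty$ topology. We write $\rho(X)=\rho(F_X)$.

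\subsection{Monotone maps}
We call a smooth map $\pi:\T^3\to\T^3$ {\it monotone} if it has positive degree and $\det D\pi\ge0$. Its {\it linear part} is its action on $H_1(\T^3,\R)=\R^3$. Its {\it frame} is the basis of $\R^3$ that the linear part sends to the standard one.

Monotone maps may collapse open sets. We therefore pull back vector fields by means of the adjugate matrix:
\[\pi^*Y=\adj(D\pi)\,(Y\circ\pi).\]
This field is smooth, and
\begin{equation}\label{adj}
D\pi(\pi^*Y)=\det(D\pi)\;Y\circ\pi,\qquad (\Phi\circ\pi)^*=\pi^*\Phi^*.
\end{equation}
Where $\det D\pi>0$, it is a positive multiple of the usual pull-back.

\section{Setting}

In this section we introduce the model network, say what it means for a flow to contain a copy of it, and produce flows containing several copies.

\subsection{The model network}
Let $(x_1,x_2,\theta)$ be coordinates on $\T^3$, with coordinate vectors $\p_1,\p_2,\p_\theta$. Given $\theta_1\ne\theta_2$ in $\T$, the network $\Gamma(\theta_1,\theta_2)$ is the union of the {\it axis} $\{x_1=x_2=0\}$ and of the two {\it loops} $\{x_{i'}=0,\ \theta=\theta_i\}$. The $i$-th loop is directed by $\p_i$.

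\begin{Definition}
A {\it model} consists of a number $r\in(0,1/2)$, disjoint closed arcs $J_1,J_2\subset\T$, closed arcs $I_i\subset\Int J_i$ with $\theta_i\in\Int I_i$, and smooth functions $\lambda,\mu_1,\mu_2\ge0$ of $\theta$, such that:
\begin{itemize}
\item[-] $\lambda$ vanishes exactly on $I_1\cup I_2$;
\item[-] $\mu_i$ is supported in $\Int J_i$ and is positive on $I_i$.
\end{itemize}
We denote the model by $(M,U)$, where
\begin{align*}
M&=\mu_1\p_1+\mu_2\p_2+\lambda\p_\theta,\\
U&=\{|x_1|<r,\ |x_2|<r\}\cup\bigcup_{i=1,2}\{|x_{i'}|<r,\ \theta\in\Int J_i\}.
\end{align*}
A vector $w=(w_1,w_2,w_\theta)$ at $(x_1,x_2,\theta)\in\T^3$ is {\it admissible} if
\begin{equation}\label{adm}
w_i\ge0\quad\hbox{and}\quad\lambda(\theta)\,w_i\ge\mu_i(\theta)\,w_\theta\qquad\hbox{for } i=1,2.
\end{equation}
\end{Definition}

The solid tori $U\cap\{\theta\in I_i\}$ are filled with closed orbits of $M$, and we call them {\it walls}. The admissible vectors at a point form a convex cone. This cone contains $M$ and the closure of
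\[\mathcal C=\{w_1>0,\ w_2>0,\ w_\theta<0\}.\]
It contains $\p_\theta$ if $\theta\notin J_1\cup J_2$. If $\theta\in I_1\cup I_2$, all its elements satisfy $w_\theta\le0$.

\subsection{Cells}

\begin{Definition}
A {\it cell} for a vector field $X$ on $\T^3$ is a model $(M,U)$ together with a monotone map $\pi$ such that:
\begin{itemize}
\item[i)] $D\pi(X(q))$ is admissible at $\pi(q)$, for every $q\in\T^3$;
\item[ii)] $X=g\,\pi^*M$ on $\pi^{-1}(U)$, for some smooth function $g>0$.
\end{itemize}
A finite family of cells $(\pi_j,M_j,U_j)$ is {\it robust} if the sets $\pi_j^{-1}(U_j)$ are pairwise disjoint and there is $\eta>0$ such that
\begin{equation}\label{robust}
D\pi_j\big(\pi_l^*(M_l+w)\big)\ \hbox{ is admissible for $M_j$ on }\pi_l^{-1}(U_l),
\end{equation}
for all $j\ne l$ and all vectors $w$ with $|w|\le\eta$.
\end{Definition}

A cell determines a side of the rotation set, by means of one subsolution and two cycles.

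\begin{Lemma}\label{side}
Let $X$ have positive third component. Let $(\pi,M,U)$ be a cell for $X$ with frame $(e_1,e_2,p)$, and let $\xi$ be the third component of the linear part of $\pi$. Then $\xi\le0$ on $\rho(X)\times\{1\}$, and both lines $\R e_i$ meet $\rho(X)\times\{1\}$.
\end{Lemma}

\begin{proof}
Take a smooth nondecreasing $H:\R\to\R$ with $H(\theta+1)=H(\theta)+1$ and $H'$ supported in $I_1$ modulo $1$. By \eqref{adm}, the lifted function $u=H\circ\theta\circ\pi$ satisfies $Du\cdot X\le0$. Since $u-\xi$ is bounded, the first claim follows.

The map $\pi$ is onto, so some point $q$ is sent to the $i$-th loop. This loop is a closed orbit of $M$ contained in $U$. By ii) and \eqref{adj}, the whole orbit of $q$ is sent into it. The lifts of $x_{i'}\circ\pi$ and $\theta\circ\pi$ are thus constant along this orbit. Every limit of its average displacements therefore lies in $\R e_i$.
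\end{proof}

\subsection{Planting networks in a linear flow}\label{planting}
Consider a vector $Z$ and finitely many affine maps $A_j:\T^3\to\T^3$ of positive determinant. Denote their frames by $(e^j_1,e^j_2,p^j)$, and let $\Gamma_j=A_j^{-1}\Gamma(\theta_1^j,\theta_2^j)$. We assume, for all $j$ and all $l\ne j$:
\begin{itemize}
\item[{\bf (P1)}] $DA_j$ sends $Z$ and $p^l$ into $\mathcal C$. It sends each $e_i^l$ either into $\mathcal C$ or to a positive multiple of some $\p_n$, $n\in\{1,2\}$.
\item[{\bf (P2)}] $\Gamma_j\cap\Gamma_l=\emptyset$. In the last case of {\bf (P1)}, $A_j$ sends the loops of $\Gamma_l$ directed by $e^l_i$ to circles $\{x_{n'}=\alpha,\ \theta=\beta\}$ with $\alpha\ne0$ and $\beta\notin\{\theta^j_1,\theta^j_2\}$.
\end{itemize}
The networks are finite unions of closed straight lines. Hence {\bf (P2)} can always be achieved by arbitrarily small translations of the $A_j$.

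For small $s>0$, take any models $(M_j,U_j)$ with $r=s$ and $J_i=[\theta^j_i-s,\theta^j_i+s]$. Choose cut-off functions with values in $[0,1]$ as follows. The function $\kappa_s$ equals $1$ on $[-s,s]$ and is supported in $(-2s,2s)$. The function $b^j_i$ equals $1$ within $4s$ of $\theta_i^j$ and vanishes beyond $5s$. Set
\begin{gather}
\chi_j=\kappa_s(x_1)\kappa_s(x_2)+\sum_{i=1,2}b_i^j(\theta)\,\kappa_s(x_{i'})\big(1-\kappa_s(x_i)\big),\label{chi}\\
Y=Z+\sum_j(\chi_j\circ A_j)\,\big(DA_j^{-1}(M_j\circ A_j)-Z\big).\label{Y}
\end{gather}
Note that $\chi_j=1$ on $U_j$, and that $Y=Z$ outside an $O(s)$-neighborhood of the networks.

\begin{Proposition}\label{plant}
There are monotone maps $G_j$, homotopic to the identity and equal to it outside any prescribed neighborhood of $A_j(\bigcup_{l\ne j}\Gamma_l)$, with the following property. For all small $s$ and any models as above, $G_j^{-1}(U_j)=U_j$, the map $G_j$ is the identity on $U_j$, and the triples $(G_j\circ A_j,M_j,U_j)$ form a robust family of cells for $Y$.
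\end{Proposition}

We defer the proof to Appendix \ref{app}.

\section{Strategy of the proof}

We start from a flow with one cell for each side of a rational polygon, and we subdivide the sides one at a time.

Section \ref{local} deals with the {\it local} problem inside a wall.
\begin{itemize}
\item[-] A $C^\infty$-small perturbation can make orbits cross the wall with any prescribed holonomy, provided that they wind many times on the way (Lemma \ref{soft}).
\item[-] A thinner wall can be left standing in the process (Proposition \ref{gate}).
\end{itemize}

Section \ref{global} deals with the {\it global} problem on a cell.
\begin{itemize}
\item[-] Opening both walls adds a cycle to the abstract graph and yields two subsolutions (Lemma \ref{sub}).
\item[-] We use these subsolutions as coordinates. After a rescaling, everything we cannot control is confined near two surfaces, where it moves in harmless directions (Lemma \ref{flat}).
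\item[-] We plant two new networks away from these surfaces and realize them through the local result (Theorem \ref{subdiv}).
\end{itemize}

In Section \ref{back} we iterate and pass to the limit. The results are collected in Section \ref{summary}.

\section{Local part: crossing a tube of closed orbits}\label{local}

Let $I$ be a compact interval with coordinate $\theta$. Let $\mathbb A=(-\varrho,\varrho)\times\T$, with coordinates $(a,y)$.

\subsection{Plugs and their holonomy}
A {\it plug} is a smooth vector field $B$ on $I\times\mathbb A$ with $B_\theta\ge0$, which is a positive multiple of $\p_\theta$ outside a compact subset of $\Int I\times\mathbb A$. A {\it gauge} is a diffeomorphism of $I\times\mathbb A$ that preserves $\theta$ and is the identity outside such a compact set.

If $B_\theta>0$, we call the plug {\it transverse}. It is then proportional to $\p_\theta+W$ with $W$ tangent to $\mathbb A$, and its orbits define a {\it holonomy} map from one end to the other. The holonomies form a group $\mathcal D$ of diffeomorphisms of $\mathbb A$. Convergence in $\mathcal D$, and for vector fields on $\mathbb A$, means $C^\infty$ convergence with supports in a fixed compact set.

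Two transverse plugs with the same holonomy differ by a gauge and a positive factor. Indeed, if $\phi_\theta$ and $\phi'_\theta$ are their holonomies up to level $\theta$, the gauge is $\phi_\theta\circ(\phi'_\theta)^{-1}$.

Given a smooth function $\ell>0$ on $\R$ and a primitive $K$ of $1/\ell$, put
\[\Sigma_\ell(\theta,a,x)=(\theta,a,x-K(\theta)).\]
Identifying $\p_y$ with $\p_x$, we have
\begin{equation}\label{shear}
\ell\,\Sigma_\ell^*(\p_\theta+W)=\p_x+\ell\,\p_\theta+\ell\,W\circ\Sigma_\ell.
\end{equation}
The choice of $K$ does not affect any of the norms below.

\begin{Definition}
A map $f\in\mathcal D$ is {\it soft} if, for every $I$, $k$ and $\eps>0$, there are a function $\ell>0$ and a plug $\p_\theta+W$ on $I\times\mathbb A$ with holonomy $f$, such that
\[\|\ell\|_{C^k(\R)}<\eps,\qquad\|\ell\,W\circ\Sigma_\ell\|_{C^k}<\eps.\]
\end{Definition}

\begin{Lemma}\label{soft}
Every element of $\mathcal D$ is soft.
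\end{Lemma}

\begin{proof}
We begin with three observations.

(a) {\it The holonomy of a transverse plug independent of $y$ is soft.} In this case $W\circ\Sigma_\ell=W$, and we can take for $\ell$ a small constant.

(b) {\it Products of soft maps are soft.} Realize the factors on disjoint compact subintervals of $I$, and glue the functions $\ell$ with a partition of unity fixed in advance.

(c) {\it If $f=g_nf_ng_n'$, where $g_n,g_n'$ are soft and $f_n\to\mathrm{id}$, then $f$ is soft.} Use three subintervals as in (b), and first fix a small constant $\ell$ on the middle one. The linear isotopy from the identity to $f_n$, suitably reparametrized, gives plugs on this interval with $W_n\to0$. Choose $n$ so that $\ell\,W_n\circ\Sigma_\ell$ is small. Then realize $g_n'$ and $g_n$ on the other two intervals.

By (c), limits of soft maps are soft. Let $\mathfrak g$ be the set of compactly supported fields on $\mathbb A$ whose flow consists of soft maps. It is closed under limits. By (b) and the Lie--Trotter formula
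\[\exp(V+V')=\lim_n\big(\exp(V/n)\exp(V'/n)\big)^n,\]
which holds in $\mathcal D$, it is a vector space.

Choose an increasing diffeomorphism $T:(-1,1)\to\R$ equal to $e^{1/(1-a)}$ near $1$ and to $-e^{1/(1+a)}$ near $-1$. The function $v=1/T'$, extended by zero, is smooth on $\R$. For $c>0$ let $h_c=T^{-1}\circ(cT)$. Near $a=1$ we have
\[1-h_c(a)=\frac{1-a}{1+(1-a)\log c},\]
and a similar formula holds near $-1$. So $h_c$ extends to a diffeomorphism of $\R$ equal to the identity outside any given neighborhood of $[-1,1]$. It sends $v\,\p_a$ to $c\,v\,\p_a$.

Now let $[a_0-\delta,a_0+\delta]\subset(-\varrho,\varrho)$, $\varphi\in C^\infty(\T)$ and
\[V=\varphi(y)\,v\big((a-a_0)/\delta\big)\,\p_a.\]
A rescaled copy of $h_c$, acting on $a$ alone, conjugates $\exp V$ to $\exp(cV)$. This copy and its inverse are soft by (a). Letting $c\to0$ and using (c), we see that $\exp V$ is soft. Since $\varphi$ is arbitrary, $V\in\mathfrak g$.

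By convolution in $a$ and Riemann sums, every field $\psi(a,y)\p_a$ with $\psi\in C_c^\infty(\mathbb A)$ is a limit of sums of such fields $V$. So it belongs to $\mathfrak g$. Conjugate it by the soft map $(a,y)\mapsto(a,y+b(a))$, where $b$ has compact support and $b'=1$ on $\supp\psi$. This shows that all the fields $\psi\,(\p_a+\p_y)$ belong to $\mathfrak g$. Hence $\mathfrak g$ contains every compactly supported field.

Finally, freezing $W$ on short intervals of $\theta$ exhibits any element of $\mathcal D$ as a limit of products of flows.
\end{proof}

\subsection{Plugs containing a wall}

\begin{Proposition}\label{gate}
Let $B$ be a plug which is independent of $y$ for $\theta$ in an open interval $I'\subset I$. Let $\nu(\theta,a)\ge0$ be smooth, with compact support in $I'\times(-\varrho,\varrho)$, and assume $B_\theta+\nu>0$ everywhere. Then, for every $k$ and $\eps>0$, there are a function $\ell>0$, a constant $\Lambda>0$ and a gauge $\Psi$ such that
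\[(\Psi\circ\Sigma_\ell)^*(B+\Lambda\nu\,\p_y)\quad\hbox{is a positive multiple of}\quad\p_x+\ell\,\p_\theta+E.\]
Here $E$ has compact support in $\Int I\times\mathbb A$, $\|E\|_{C^k}<\eps$ and $\|\ell\|_{C^k(\R)}<\eps$.
\end{Proposition}

\begin{proof}
Choose $\theta_-<\theta_+$ in $I'$ with $\supp\nu\subset\{\theta_-<\theta<\theta_+\}$. Let $\sigma(\theta)$ be smooth and close to $\theta$, equal to $\theta_\pm$ near $\theta_\pm$, and equal to $\theta$ outside small neighborhoods of these points. The holonomy of $B$ from level $\sigma(\theta)$ to level $\theta$ defines a gauge. It commutes with translations in $y$ and is the identity near $\supp\nu$. After applying it, $B$ is parallel to $\p_\theta$ near $\theta_\pm$.

Thus $B$ splits into three plugs. The outer two are transverse. By Lemma \ref{soft} and \eqref{shear}, they take the required form after a further gauge.

On the middle plug take $\ell$ constant and $\Lambda=1/\ell$. Since $B$ is independent of $y$ there,
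\[\frac{\ell}{B_\theta+\nu}\;\Sigma_\ell^*(B+\Lambda\nu\,\p_y)=\p_x+\ell\,\frac{B}{B_\theta+\nu}.\]
This has the required form, with $E=O(\ell)$ in $C^k$. We glue the three functions $\ell$ near $\theta_\pm$, as in (b) above.
\end{proof}

\section{Global part: subdividing a cell}\label{global}

Throughout this section we fix a model $(M,U)$.

\subsection{The new cycle and its subsolutions}\label{open}
Let $\ell_i>0$ be a smooth function on $J_i$. Put
\[\lambda^\sharp=\lambda+\mu_1\ell_1+\mu_2\ell_2>0,\qquad M^\sharp=\mu_1\p_1+\mu_2\p_2+\lambda^\sharp\p_\theta,\qquad N_i=\int_\T\frac{\mu_i}{\lambda^\sharp}\,d\theta,\]
and assume that $N_1,N_2$ are integers. Let $K_i$ be a primitive of $\mu_i/\lambda^\sharp$ that takes integer values outside $\Int J_i$. Note that $K_i'=1/\ell_i$ on $I_i$. The diffeomorphism
\[\Sigma(x_1,x_2,\theta)=(y_1,y_2,\theta),\qquad y_i=x_i-K_i(\theta),\]
sends $M^\sharp$ to $\lambda^\sharp\p_\theta$.

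Fix a cut-off function $0\le\kappa\le1$, equal to $1$ on $[-r/2,r/2]$ and supported in $(-r,r)$. We open the walls by replacing $M$ with
\[M^\circ=M+\sum_{i=1,2}\kappa(x_{i'})\,\mu_i\,\ell_i\,\p_\theta.\]

The abstract graph of the network explains the role of the $y_i$. It has two vertices, a loop at each, and two edges forming a cycle. Orbits now follow this cycle, in the homology class $N_1\p_1+N_2\p_2+\p_\theta$. Given a linear form, weigh each edge by the value of the form on its displacement. As in \cite{SS}, discrete subsolutions exist when no cycle has negative weight, and the cycles of zero weight make up the Aubry set. For $dx_i-N_i\,d\theta$, the Aubry set consists of the new cycle and one loop. The function $y_i$ extends the discrete datum along the arcs, and the next lemma shows that it is monotone off the network as well.

\begin{Lemma}\label{sub}
We have $dy_1(M^\circ),dy_2(M^\circ),d\theta(M^\circ)\ge0$. If $w$ is admissible, then $dy_1(w),dy_2(w)\ge0$. If moreover $\theta\in I_i$, then $w_\theta\le0$ and $dy_i(w)\ge|w_\theta|/\ell_i$.
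\end{Lemma}

\begin{proof}
We have $dy_i(w)=w_i-\mu_iw_\theta/\lambda^\sharp$. The first claim follows from $0\le M^\circ_\theta\le\lambda^\sharp$. The others follow from \eqref{adm} and $\lambda\le\lambda^\sharp$.
\end{proof}

\subsection{Two new networks}\label{two}
We work in another copy of $\T^3$, with coordinates $(z_1,z_2,t)$. Set
\begin{gather*}
\ee_1=(1,0,0),\quad\ee_2=(0,1,0),\quad\mm=(0,0,1),\quad Z=(1,1,1),\\
\pp_1=(2,-1,2),\quad\pp_2=(-1,2,2),\quad\nn_i=4\ee_i-\pp_i.
\end{gather*}
Let $A_1,A_2$ be affine maps with linear parts
\[(z_1+2z_2,\ t+2z_2,\ -z_2)\qquad\hbox{and}\qquad(t+2z_1,\ z_2+2z_1,\ -z_1).\]
Both have determinant $1$. Their frames are $(\ee_1,\mm,\pp_1)$ and $(\mm,\ee_2,\pp_2)$. The map $DA_2$ acts by
\begin{equation}\label{table}
\begin{gathered}
\ee_1\mapsto(2,2,-1),\qquad\pp_1\mapsto(6,3,-2),\qquad Z\mapsto(3,3,-1),\\
\nn_1\mapsto(2,5,-2),\qquad\nn_2\mapsto(0,4,-1).
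\end{gathered}
\end{equation}
For $DA_1$, exchange the indices $1,2$ and the first two entries. Thus {\bf (P1)} holds.

The networks have to avoid the {\it obstacle} $O^\delta=O_1^\delta\cup O_2^\delta$, where
\[O_1^\delta=\big\{t\in[0,\tfrac12],\ |z_2+\tfrac t2|\le\delta\big\},\qquad O_2^\delta=\big\{t\in[\tfrac12,1],\ |z_1-\tfrac{1-t}2|\le\delta\big\}.\]

\begin{Lemma}\label{position}
We can choose the $A_i$, the networks $\Gamma_i$ and $\delta>0$ so that {\bf (P2)} holds and:
\begin{itemize}
\item[i)] $\Gamma_1$ and $\Gamma_2$ avoid $O^\delta$;
\item[ii)] the two tori $\{z_{i'}=\mathrm{const}\}$ containing the loops of $\Gamma_i$ avoid $O_i^\delta$;
\item[iii)] the loop of $\Gamma_i$ directed by $\ee_i$ lies at a level $t\in(\frac{i-1}2,\frac i2)$.
\end{itemize}
\end{Lemma}

\begin{proof}
As the axis of $\Gamma_2$ take $\gamma(\sigma)=(\frac14-\frac\sigma2,\frac18+\sigma,\sigma)$, $\sigma\in[0,2]$. Along it, modulo $1$, we have $z_2+\frac t2\in[\frac18,\frac78]$ when $t\in[0,\frac12]$, and $z_1-\frac{1-t}2=\pm\frac14$ when $t\in[\frac12,1]$.

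Attach the loop directed by $\mm$ at $\gamma(\frac54)=(-\frac38,\frac38,\frac14)$, and the loop directed by $\ee_2$ at $\gamma(\frac34)=(-\frac18,\frac78,\frac34)$. On $O_1^0$ we have $z_2\in[-\frac14,0]$, and on $O_2^0$ we have $z_1\in[0,\frac14]$. So i)--iii) hold for $\Gamma_2$ with $\delta=0$.

The involution $(z_1,z_2,t)\mapsto(-z_2,-z_1,-t)$ exchanges $O^0_1$ and $O^0_2$, and carries $\Gamma_2$ to a suitable $\Gamma_1$. A small translation of $\Gamma_1$ gives {\bf (P2)}, and compactness gives $\delta$.
\end{proof}

We apply Proposition \ref{plant}, with $G_i$ equal to the identity near $A_i(O^\delta)$. It gives models $(M_i,U_i)$ and the field $Y$ in \eqref{Y}. For small $s$, Lemma \ref{position} shows that $Y=Z$ on $O^\delta$ and that $A_i^{-1}(\overline{U_i})$ avoids $O^\delta$. It also shows that, on $A_i(O_i^\delta)$, the third coordinate avoids the arcs $J_1,J_2$ of $M_i$. Together with \eqref{table}, this yields:
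\begin{equation}\label{harmless}
\begin{gathered}
\hbox{both maps $D(G_j\circ A_j)$ send $\ee_1,\ee_2,\nn_1,\nn_2,Z$ at points of $O^\delta$,}\\
\hbox{and $\pp_i$ at points of $O_i^\delta$, to admissible vectors.}
\end{gathered}
\end{equation}
The component $Y_t$ is nonnegative. It vanishes only near the loops in iii), at points where $Y$ is a positive multiple of $\ee_1$ or $\ee_2$.

\subsection{Squeezing the rest of the flow into the obstacle}
Fix compact arcs $I_i^0\subset\Int I_i$ and open arcs $S_i$ with $\overline{S_i}\subset\Int I_i^0$. Let $t_i:\R\to\R$ be smooth and nondecreasing, with $t_i(\theta+1)=t_i(\theta)+\frac12$ and $t_i'>0$ exactly over $S_i$. We normalize both functions to vanish at the left endpoint of a lift of $S_1$.

Let $h$ be an increasing lift of a circle diffeomorphism, sending $(-r/4,r/4)$ onto $(\delta,1-\delta)$. Let $c$ be an even integer with $c\min h'\ge1$. We define a monotone map by
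\[\Phi_0(y_1,y_2,\theta)=\Big(h(y_1+ct_1)+\frac{t_1-t_2}2,\ \ h(y_2+ct_2)+\frac{t_2-t_1}2,\ \ t_1+t_2\Big).\]
It depends neither on $s$ nor on the $\ell_i$. If $\theta\notin S_1\cup S_2$, then $t\in\{0,\frac12\}$ modulo $1$, and $D\Phi_0$ is diagonal with last entry zero. At such points $\Phi_0^*Y$ is a positive multiple of $\p_\theta$. Elsewhere $\Phi_0$ is a local diffeomorphism, so $\Phi_0^*Y$ never vanishes.

\begin{Lemma}\label{flat}
{\rm i)} Suppose that $\Phi_0(y_1,y_2,\theta)\notin O^\delta$. If $\theta\in S_i$, then $|y_{i'}|<r/4$. If $\theta\notin S_1\cup S_2$, then $|y_1|,|y_2|<r/4$.

{\rm ii)} There is $L>0$ such that $D\Phi_0$ sends any vector with $dy_1,dy_2\ge0$ into
\[\begin{array}{ll}
\cone(\ee_1,\ee_2)&\hbox{if }\theta\notin S_1\cup S_2,\\
\cone(\ee_1,\ee_2,\pp_i)&\hbox{if }\theta\in S_i\hbox{ and }d\theta\ge0,\\
\cone(\ee_1,\ee_2,\nn_i)&\hbox{if }\theta\in S_i,\ d\theta\le0\hbox{ and }dy_i\ge L|d\theta|.
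\end{array}\]
\end{Lemma}

\begin{proof}
Outside $S_i$ the number $ct_i$ is an integer. So, modulo $1$, we have $z_2+\frac t2=h(y_2)$ when $t\in[0,\frac12]$, and $z_1-\frac{1-t}2=h(y_1)$ when $t\in[\frac12,1]$. This gives i).

The first case of ii) is clear. If $\theta\in S_i$, then $dt=t_i'\,d\theta$ and the image vector is
\[h'(y_{i'})\,dy_{i'}\,\ee_{i'}+\frac{dt}2\,\pp_i+\Big(h'(y_i+ct_i)\,(dy_i+c\,dt)-\frac{dt}2\Big)\ee_i.\]
For $dt\ge0$, the last coefficient is nonnegative by the choice of $c$. For $dt\le0$ and $L$ large, it is at least $2|dt|$. We conclude because $\frac{dt}2\pp_i+2|dt|\,\ee_i=\frac{|dt|}2\nn_i$.
\end{proof}

\subsection{From local to global}
Consider the tubes
\[T_i=\{\theta\in I_i^0,\ |y_{i'}|<r/2\}=\{\theta\in I_i^0,\ |x_{i'}|<r/2\}\subset U,\]
which are preserved by $\Sigma$. With $(a,y)=(y_{i'},y_i)$ we are in the setting of Section \ref{local}, and $\Sigma=\Sigma_{\ell_i}$ on $T_i$. Let $0\le\zeta(a)\le1$ be smooth, equal to $0$ for $|a|\le r/4$ and to $1$ for $|a|\ge r/3$. Then
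\[B_i=\zeta\,\p_\theta+(1-\zeta)\,\Phi_0^*Y\]
is a plug on $T_i$.

We are still free to multiply the function $\mu_i$ of the model $M_i$ by a constant $1+\Lambda_i\ge1$. This preserves all the properties in Subsection \ref{two}, and does not change $B_{i'}$. We denote the resulting plug on $T_i$ by $B_i^{\Lambda_i}$.

\begin{Lemma}\label{symm}
For small $s$ there are a gauge $\Xi_i$ and a pair $(\overline B_i,\nu_i)$ satisfying the assumptions of Proposition \ref{gate}, such that $\Xi_i^*B_i^\Lambda$ is a positive multiple of $\overline B_i+\Lambda\nu_i\p_y$ for every $\Lambda\ge0$.
\end{Lemma}

The proof is given in Appendix \ref{app}. We fix such an $s$ and come to the main result of the section.

\begin{Thm}\label{subdiv}
Let $k\in\mathbb N$ and $\eps>0$. For all sufficiently large integers $n_1,n_2$, there are a smooth field $M'$ on $U$, models $(M_i,U_i)$ and monotone maps $\Phi_i$, $i=1,2$, such that:
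\begin{itemize}
\item[i)] $\|M'-M\|_{C^k}<\eps$, and $M'-M$ is supported in a compact subset of $U$ that depends only on $(M,U)$;
\item[ii)] the sets $\Phi_i^{-1}(U_i)$ are disjoint subsets of $U$, and on them $M'=g_i\,\Phi_i^*M_i$, with $g_i$ smooth, positive and bounded;
\item[iii)] $D\Phi_i$ sends $M'(q)$ for $q\in U$, and every admissible vector at $q\notin U$, to a vector admissible for $M_i$;
\item[iv)] the two triples $(\Phi_i,M_i,U_i)$ satisfy \eqref{robust} for some $\eta>0$;
\item[v)] with $m=n_1\p_1+n_2\p_2+\p_\theta$, the frames of $\Phi_1$ and $\Phi_2$ begin with $(\p_1,m)$ and $(m,\p_2)$, and the third component of the linear part of $\Phi_i$ is negative on $\p_{i'}$.
\end{itemize}
\end{Thm}

\begin{proof}
By Lemma \ref{symm} and Proposition \ref{gate}, there are $\ell_i$, $\Lambda_i$ and gauges $\Psi_i$ such that
\begin{equation}\label{real}
(\Psi_i\circ\Sigma_{\ell_i})^*B_i^{\Lambda_i}\quad\hbox{is a positive multiple of}\quad\p_i+\ell_i\p_\theta+E_i,
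\end{equation}
with $\ell_i$ and $E_i$ as small as we wish in $C^k$. We require in particular $\ell_i\le1/L$. From now on $M_i$ and $Y$ include the factors $1+\Lambda_i$.

Take a fixed bump function $0\le b\le1$, supported in $I_i\setminus I_i^0$ and equal to $1$ on some arc. Replace $\ell_i$ with $(1-\varsigma b)\ell_i$, where $0\le\varsigma<1$. This function is small uniformly in $\varsigma$, while $N_i$ varies continuously and tends to infinity as $\varsigma\to1$. So we can arrange $N_i=n_i+c/2$ for any large integer $n_i$. On $I_i^0$ this changes $K_i$ only by a constant, which amounts to translating $E_i$.

Let $\Psi$ equal $\Psi_i$ on $T_i$ and the identity elsewhere. We define
\[M'=M^\circ+\mu_1E_1+\mu_2E_2,\qquad\Phi=\Phi_0\circ\Psi\circ\Sigma,\qquad\Phi_i=G_i\circ A_i\circ\Phi,\]
where $\mu_1,\mu_2$ are the functions of the model $M$. Item i) is clear. The map $\Psi$ acts trivially on homology, so the linear part of $\Phi$ is $(x_1-n_1\theta,\,x_2-n_2\theta,\,\theta)$. This gives v).

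On $T_i$ we have $M'=\mu_i(\p_i+\ell_i\p_\theta+E_i)$. By \eqref{real}, this is a positive multiple of $(\Psi\circ\Sigma)^*B_i^{\Lambda_i}$. We now distinguish two cases for a point $q\in\T^3$.

\smallskip
{\it Case 1: $\Phi(q)\notin O^\delta$.} We claim that $q\in U$ and that $M'(q)$ is a positive multiple of $\Phi^*Y(q)$.

If $q\in T_i$, Lemma \ref{flat} i) gives $\zeta=0$ at $\Psi(\Sigma(q))$, and the claim follows. If $q\notin T_1\cup T_2$, the same lemma excludes $\theta\in S_1\cup S_2$, and then gives $|y_1|,|y_2|<r/4$. Recall that $y_i=x_i$ for $\theta\notin\Int J_i$. Hence $q\in U$ and $M'=M^\circ=M^\sharp$ at $q$. Both $D\Sigma(M^\sharp)$ and $\Phi_0^*Y$ are positive multiples of $\p_\theta$ there, which proves the claim.

The compact sets $A_i^{-1}(\overline{U_i})$ are disjoint and avoid $O^\delta$. So the claim and Proposition \ref{plant} give ii). By \eqref{adj}, they also give iii) at $q$, because $G_i\circ A_i$ defines a cell for $Y$. Item iv) follows from \eqref{adj} and the robustness in Proposition \ref{plant}.

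\smallskip
{\it Case 2: $\Phi(q)\in O^\delta$.} Let $w$ be one of the vectors in iii). Note that if $\theta\in S_i$, then $\Phi(q)\in O_i^\delta$.

If $q\in T_i$, then $D\Phi(w)$ is a nonnegative combination of $D\Phi_0(\p_\theta)$ and $Y=Z$. If $q\notin T_1\cup T_2$, then $\Psi$ is the identity near $\Sigma(q)$, and $w$ is either $M^\circ(q)$ or admissible, so Lemma \ref{sub} applies. In all these situations, Lemma \ref{flat} ii) shows that $D\Phi(w)$ is a nonnegative combination of the vectors listed in \eqref{harmless}. This gives iii) at $q$.
\end{proof}

\section{Back to the two-torus}\label{back}

By a {\it polygon} we mean a compact convex polygon with nonempty interior and rational vertices. Its vertices are its extreme points.

\begin{Definition}
A smooth field $X$ on $\T^3$ with positive third component is {\it adapted} to a polygon $P$ if it has a robust family of cells, one for each side of $P$, with the following property. The frame of the cell of a side $[v,v']$ begins with positive multiples of $(v,1)$ and $(v',1)$, in some order, and the form $\xi$ of Lemma \ref{side} is nonpositive on $P\times\{1\}$.
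\end{Definition}

By Lemma \ref{side} and the convexity of rotation sets, an adapted field satisfies $\rho(X)=P$.

\subsection{Adding a vertex}

\begin{Proposition}\label{start}
Every polygon $P$ admits an adapted field.
\end{Proposition}

\begin{proof}
For the $j$-th side $[v,v']$, choose a rational point $w_j\notin P$ near its midpoint. Let $(e_1^j,e_2^j,p^j)$ be positive multiples of $(v,1),(v',1),(w_j,1)$. We order $v,v'$ and scale the vectors so that they form the frame of an affine map $A_j$ of $\T^3$ with positive determinant. Let $Z=(z,1)$, with $z\in\Int P$.

Consider the set of $u\in\R^2$ with $DA_j(u,1)\in\mathcal C$. It is the part of the open angle at $w_j$, spanned by $v$ and $v'$, that lies beyond the side. Once $w_j$ is close enough to the midpoint, this set contains any given compact subset of the open half-plane bounded by the side and containing $z$. Hence {\bf (P1)} holds. Small translations give {\bf (P2)}.

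The field \eqref{Y} has positive third component, and it is adapted to $P$ by Proposition \ref{plant}.
\end{proof}

\begin{Proposition}\label{step}
Let $X$ be adapted to $P$, and let $[v,v']$ be a side of $P$. Every $C^\infty$ neighborhood of $X$ contains a field adapted to a polygon $P'$ whose vertices are those of $P$ together with one more point $v''$. This point can be taken arbitrarily close to the midpoint of $[v,v']$.
\end{Proposition}

\begin{proof}
Let $(\pi,M,U)$ be the cell of the side, with frame $(e_1,e_2,p)$, and let $\eta$ be the robustness constant of the family. Apply Theorem \ref{subdiv} with $\eps<\eta/2$. Set $X'=g\,\pi^*M'$ on $\pi^{-1}(U)$, and $X'=X$ elsewhere. By item i) of the theorem, $X'$ is smooth and as close to $X$ as we wish. In particular, its third component is positive.

By \eqref{robust}, the other cells are still cells for $X'$. By ii), iii) and \eqref{adj}, the triples $(\Phi_i\circ\pi,M_i,U_i)$ are cells for $X'$ as well. The required disjointness follows from ii). We check \eqref{robust} for the three kinds of new pairs.
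\begin{itemize}
\item[-] For the two new cells, it follows from iv) and \eqref{adj}.
\item[-] The vectors $\pi_l^*(M_l+w)$ of an old cell, with $|w|\le\eta$, are sent by $D\pi$ to admissible vectors at points outside $U$. By iii), $D\Phi_i$ sends these to admissible vectors.
\item[-] On the domain of a new cell, $(\Phi_i\circ\pi)^*(M_i+w)$ is a positive multiple of $\pi^*(M'+g_i\Phi_i^*w)$. For small $w$ we have $|M'+g_i\Phi_i^*w-M|\le\eta$, so the old cells accept this vector.
\end{itemize}

It remains to choose $n_1,n_2$. Let $(v'',1)$ be proportional to $n_1e_1+n_2e_2+p$. The third components $\tau_1,\tau_2$ of $e_1,e_2$ are positive rationals. Take $n_1,n_2$ large with $n_1\tau_1=n_2\tau_2$. Then $v''$ is rational and close to the midpoint of the side, and $\xi(v'',1)>0$. So $v''$ lies just outside $P$, and all the vertices of $P$ remain vertices of the convex hull $P'$ of $P\cup\{v''\}$. By v), the two new cells correspond to the sides $[v,v'']$ and $[v'',v']$, with the correct signs.
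\end{proof}

\subsection{The limit}

\begin{Thm}\label{limit}
Let $X_0$ be adapted to a polygon $P_0$. Every $C^\infty$ neighborhood of $X_0$ contains a field $X$, with positive third component, such that $\rho(X)$ is strictly convex and has all the vertices of $P_0$ on its boundary.
\end{Thm}

\begin{proof}
We apply Proposition \ref{step} repeatedly. Each time we choose a longest side, and we make the two new sides shorter than $2/3$ of it. We obtain fields $X_n$ adapted to increasing polygons $P_n$, and the maximal length of the sides of $P_n$ tends to zero.

Once $X_n$ is defined, we choose a closed $C^\infty$ neighborhood $\mathcal V_n$ of it, of diameter less than $2^{-n}$ in a complete metric. We take $\mathcal V_0$ inside the given neighborhood, and $\mathcal V_n\subset\Int\mathcal V_{n-1}$. By Theorem \ref{MZ}, we can ensure that every field in $\mathcal V_n$ has positive third component and rotation set within $2^{-n}$ of $P_n$. We then pick $X_{n+1}$ in $\Int\mathcal V_n$.

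The $X_n$ converge to a smooth field $X\in\bigcap_n\mathcal V_n$. Set $Q=\rho(X)$. Since $P_n\subset\rho(X_l)$ for all $l\ge n$, Theorem \ref{MZ} applied at $F_X$ gives $P_n\subset Q$. Therefore $Q$ is the closure of $\bigcup_nP_n$.

Every interior point of $Q$ is interior to some $P_l$. A vertex of $P_n$ is a vertex of all later polygons, so it lies on $\p Q$. These vertices are dense in $\p Q$, because $P_n\to Q$ and the sides of $P_n$ shrink to zero. A nontrivial segment in $\p Q$ would then contain three vertices of one polygon $P_n$, which is impossible.
\end{proof}

\section{Summary of the Main Results}\label{summary}

\noindent{\bf Main Theorem.} {\it Let $P\subset\R^2$ be a compact convex polygon with rational vertices and nonempty interior. There is a lift $F_0$ of a $C^\infty$ diffeomorphism of $\T^2$ isotopic to the identity, with $\rho(F_0)=P$, for which the following holds.
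\begin{itemize}
\item[(i)] {\sc (Strict convexity)} Every $C^\infty$ neighborhood of $F_0$ contains a lift $F$ of a $C^\infty$ diffeomorphism such that $\rho(F)$ is strictly convex and has the vertices of $P$ on its boundary.
\item[(ii)] {\sc (Extreme points)} This set $\rho(F)$ has uncountably many extreme points. For all but countably many of them, the two coordinates and $1$ are rationally independent.
\end{itemize}
Moreover:
\begin{itemize}
\item[(iii)] {\sc (Density)} The strictly convex bodies that are rotation sets of $C^\infty$ diffeomorphisms of $\T^2$ are dense, for the Hausdorff distance, among the nonempty compact convex subsets of $\R^2$.
\end{itemize}}

\begin{proof}
(i) Take $F_0=F_{X_0}$ with $X_0$ given by Proposition \ref{start}, and apply Theorem \ref{limit}.

(ii) Every boundary point is extreme, and each rational line contains at most two of them.

(iii) Rational polygons are dense. By Theorem \ref{MZ}, the set $\rho(F)\supset P$ in (i) is as close to $P$ as we wish.
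\end{proof}

\appendix
\section{}\label{app}

\begin{proof}[Proof of Proposition \ref{plant}]
Fix $j$, work in the coordinates given by $A_j$, and drop the index $j$. Choose $C>0$ so that all the vectors of $\mathcal C$ occurring in {\bf (P1)} are interior to the cone
\[\mathcal C'=\{w_\theta\le0,\ |w_\theta|\le Cw_1,\ |w_\theta|\le Cw_2\}.\]
This cone also contains $\p_1$ and $\p_2$.

The loops parallel to $\p_1$ or $\p_2$ need special care, since an inequality in \eqref{adm} is an equality along them. We make the corresponding coordinate locally constant there. For small $d>0$, consider the Lipschitz function
\[\psi_0(x,\theta)=\mathrm{sign}(x)\,\min\big\{|x|,\ (d-|x|-|\theta|/C)^+\big\}.\]
The gradient of $x-\psi_0$ is almost everywhere $(0,0)$, $(1,0)$ or $(2,\pm1/C)$. Mollify $\psi_0$ with a narrow even kernel. The resulting $\psi$ has small support and equals $x$ near the origin. Moreover, $x-\psi$ is nondecreasing along every vector with $|w_\theta|\le Cw_x$.

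Put $G=(u_1,u_2,\theta)$, where
\[u_{n'}=x_{n'}-\sum\psi(x_{n'}-\alpha,\theta-\beta),\]
the sum being over the distinct circles directed by $\p_n$ in {\bf (P2)}. For small $d$, the terms of each sum have disjoint supports, which avoid $\{x_{n'}=0\}$ and $\{\theta=\theta_1\}\cup\{\theta=\theta_2\}$. Each $u_n$ is nondecreasing in $x_n$, so $G$ is monotone. For small $s$, the map $G$ is the identity near $\supp\chi$, and $G^{-1}(U)=U$. Furthermore, $DG$ sends $\mathcal C'$ into $\overline{\mathcal C}$.

On $\supp\chi$ we have $Y=\chi M+(1-\chi)Z$, which is admissible, and $Y=M$ on $U$. Elsewhere $Y\in\mathcal C'$ by {\bf (P1)}. So we have a cell.

For robustness, let $q\in A_l^{-1}(\overline{U_l})$ with $l\ne j$. There are two possibilities. Either $Y(q)$ is interior to $\mathcal C'$, or $q$ lies in the closure of a wall around one of the loops in {\bf (P2)}.

In the first case, $DG$ sends all nearby vectors at nearby points into $\overline{\mathcal C}$. In the second case, $Y(q)$ is a positive multiple of some $\p_n$. For small $s$, the function $u_{n'}$ is constant near $q$, and $\mu_1=\mu_2=0$ there. Also, $u_n$ is nondecreasing along all vectors close to $Y(q)$. So again all nearby vectors are sent to admissible ones. Compactness provides $\eta$.
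\end{proof}

\begin{proof}[Proof of Lemma \ref{symm}]
By Lemma \ref{position}, the loop of $\Gamma_i$ directed by $\ee_i$ is the image under $\Phi_0$ of a circle $\{\theta=\theta_0,\ a=a_0\}$, with $\theta_0\in S_i$ and $|a_0|<r/4$. Let $t_0$ be its level. Fix a small rectangle $R$ around $(\theta_0,a_0)$, independent of $s$. We choose it so that $\Phi_0(R\times\T)$ meets $\Gamma_1\cup\Gamma_2$ only in this loop and in a short arc of the axis of $\Gamma_i$.

{\it Step 1: correcting the angle.} For fixed $\theta$, the function $z_i\circ\Phi_0$ is an increasing circle diffeomorphism of $y$, while $z_{i'}\circ\Phi_0$ and $t\circ\Phi_0$ do not depend on $y$. Interpolate linearly between the lift of its inverse and the identity, with a cut-off in $(\theta,a)$. This gives a gauge $\Xi'$ such that $z_i\circ\Phi_0\circ\Xi'=y$ over $R$. Set $B={\Xi'}^*B_i$.

Let $(\tilde x_1,\tilde x_2,\tilde\theta)$ be the coordinates given by $A_i$, with the loop at $\tilde\theta=\tilde\theta_i$. Then
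\[t-t_0=\tilde x_{i'}+2(\tilde\theta-\tilde\theta_i).\]
Consider the slab $\{|t-t_0|\le6s\}$. In it, over $R$, the cut-off \eqref{chi} can be nonzero only where $|\tilde x_{i'}|<2s$, hence where $|\tilde\theta-\tilde\theta_i|<4s$. So it equals $\kappa_s(\tilde x_{i'})$. It follows that $B$ is independent of $y$ on the part of the slab over $R$.

Multiplying the function $\mu_i$ of $M_i$ by $1+\Lambda$ adds to $B$ a term $\Lambda\nu_i(\theta,a)\p_y$. Here $\nu_i\ge0$ is supported in $\{|t-t_0|\le4s\}$, within distance $O(s)$ of $(\theta_0,a_0)$. It is positive wherever $B_\theta=0$.

{\it Step 2: straightening the rest of the slab.} On the slab, let $\widehat B$ be the average of $B$ with respect to $y$. It equals $B$ over $R$. The fields $B+\nu_i\p_\theta$ and $\widehat B+\nu_i\p_\theta$ are transverse to the levels of $\theta$. In the slab, $Y$ is a nonnegative combination of $Z,\pp_1,\pp_2,\mm,\ee_i$. So both fields satisfy $|da|\le C\,d\theta$, with $C$ independent of $s$.

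Let $\Xi''$ be the diffeomorphism of the slab that preserves $\theta$, is the identity on the bottom, and sends the orbits of $\widehat B+\nu_i\p_\theta$ to those of $B+\nu_i\p_\theta$. It is the identity for $|a|$ near $r/2$. For small $s$ it is also the identity near $\supp\nu_i$, because the backward orbits of those points stay over $R$, where the two fields agree. Hence ${\Xi''}^*B$ is a positive multiple of $\widehat B$, with factor $1$ near $\supp\nu_i$.

Restrict $\Xi''$ to $\{|t-t_0|\le5s\}$, and extend it to a gauge by running the isotopy $\theta\mapsto\Xi''_\theta$ back to the identity on both sides. Set $\Xi_i=\Xi'\circ\Xi''$. Finally, let $\overline B_i$ be a positive multiple of $\Xi_i^*B_i$ that equals $\widehat B$ on $\{|t-t_0|\le5s\}$. The pair $(\overline B_i,\nu_i)$ has the required properties.
\end{proof}

\end{document}
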